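\documentclass[a4paper,10pt]{amsart}
\usepackage[top=0.8in, bottom=0.8in, left=1.25in, right=1.25in]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\vir}{\mathrm{vir}}
\newcommand{\oO}{\mathcal{O}}
\newcommand{\xX}{\mathcal{X}}
\newcommand{\yY}{\mathcal{Y}}
\newcommand{\zZ}{\mathcal{Z}}
\newcommand{\uU}{\mathcal{U}}
\newcommand{\hH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\fE}{\mathfrak{E}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fT}{\mathfrak{T}}
\newcommand{\Bun}{\mathfrak{Bun}}
\newcommand{\BC}{\mathbb{C}}
\newcommand{\BD}{\mathbb{D}}
\newcommand{\BF}{\mathbb{F}}
\newcommand{\BQ}{\mathbb{Q}}
\newcommand{\BZ}{\mathbb{Z}}
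\newcommand{\p}{\mathbb{P}}
\newcommand{\dR}{\mathbf{R}}
\newcommand{\sG}{\mathsf{G}}
\newcommand{\sP}{\mathsf{P}}
\newcommand{\pt}{\mathsf{p}}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Tot}{Tot}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\At}{At}
\DeclareMathOperator{\str}{str}

\title[Stable pairs and genus two GV invariants]
{Stable pairs and genus two Gopakumar-Vafa invariants \\ of holomorphic symplectic 4-folds in all curve classes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cao, Oberdieck and Toda defined genus two Gopakumar-Vafa invariants of holomorphic symplectic 4-folds in primitive curve classes, and conjectured that they are integers which count stable pairs of Euler characteristic $-1$. For imprimitive classes no formula was proposed. In this paper, we find the genus two multiple cover formula, and prove the correspondence with stable pairs for every projective holomorphic symplectic 4-fold, every curve class and every stability chamber. The main step is a universal formula for families of Calabi-Yau 4-folds.
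\end{abstract}

\maketitle

\section{Introduction}

\subsection{Gopakumar-Vafa invariants}
Let $X$ be a smooth complex projective 4-fold with a holomorphic symplectic form $\sigma$, and let $\beta\in H_2(X,\BZ)$ be a non-zero curve class. The reduced virtual class of $\overline{M}_{g,l}(X,\beta)$ has dimension $2-g+l$. So one expects finitely many curves of genus two on $X$, and none of higher genus. Writing $\langle\cdots\rangle_{g,\beta}$ for reduced Gromov-Witten invariants, we set
\begin{equation}\label{six}
\begin{aligned}
G^1_\beta&=\langle\,\rangle_{2,\beta}, & G^2_\beta&=\langle c_2\rangle_{1,\beta}, & G^3_\beta&=\langle c_2,c_2\rangle_{0,\beta},\\
G^4_\beta&=\langle \Delta\rangle_{0,\beta}, & G^5_\beta&=\langle \psi\, c_2\rangle_{0,\beta}, & G^6_\beta&=\langle \psi^3\rangle_{0,\beta}.
\end{aligned}
\end{equation}
Here $c_2=c_2(T_X)$, the diagonal $\Delta\in H^8(X\times X)$ is inserted at two markings, and $\psi$ is the cotangent line class at the only marking.

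The number $G^1_\beta$ does not count genus two curves, because rational and elliptic curves contribute to it. For \emph{primitive} $\beta$, Cao, Oberdieck and Toda \cite{COT1} worked out these contributions in an ideal geometry. Written in terms of \eqref{six}, their genus two Gopakumar-Vafa invariant is
\begin{equation}\label{primitive}
n_{2,\beta}=G^1_\beta+\frac{G^2_\beta}{24}+\frac{G^3_\beta}{1152}-\frac{G^4_\beta}{48}+\frac{G^5_\beta}{48}+\frac{G^6_\beta}{48}.
\end{equation}
In an imprimitive class one must also account for multiple covers of all curves of genus at most two, including reducible and nodal ones. We propose the following.

\begin{defi}\label{def gv}
For any non-zero curve class $\beta$, the genus two Gopakumar-Vafa invariant is
$$n_{2,\beta}:=\sum_{k\alpha=\beta}\mu(k)\left(k^3G^1_\alpha+\frac{k\,G^2_\alpha}{24}+\frac{G^3_\alpha}{1152\,k}-\frac{G^4_\alpha}{48\,k}+\frac{G^5_\alpha}{48\,k^3}+\frac{G^6_\alpha}{48\,k^5}\right),$$
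where $\mu$ is the M\"obius function, $k\geqslant 1$ and $\alpha\in H_2(X,\BZ)$.
\end{defi}

The exponent of $k$ is $3g-3+l$ minus the power of $\psi$. The same exponents occur in Oberdieck's multiple cover conjecture for varieties of $K3^{[n]}$ type \cite{Ob}.

\subsection{GV/Pairs correspondence in genus two}
Fix an ample class $\omega$. Let $P^t_n(X,\beta)$ be the moduli space of $Z_t$-stable pairs $(F,s)$ of Cao and Toda \cite{CT}, where $F$ is a one dimensional sheaf with $[F]=\beta$, $\chi(F)=n$, and $s\in H^0(F)$. For generic $t>n/(\omega\cdot\beta)$ it is projective. The first chamber parametrizes Joyce-Song (JS) pairs and the last one Pandharipande-Thomas pairs. Given an orientation, there is a reduced $\mathrm{DT}_4$ virtual class of dimension $n+1$ \cite{OT1,KiP}, and we put
$$P^t_{-1,\beta}:=\int_{[P^t_{-1}(X,\beta)]^{\vir}}1.$$
Our main result is the following.

\begin{thm}\emph{(\S\ref{sect proof})}\label{main}
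Let $X$ be any projective holomorphic symplectic 4-fold and $\beta$ any non-zero curve class. For a suitable orientation and every generic $t>-1/(\omega\cdot\beta)$, we have
$$P^t_{-1,\beta}=n_{2,\beta}.$$
In particular, $n_{2,\beta}\in\BZ$.
\end{thm}

The orientation is induced by Karpov's canonical one \cite{Ka1}, up to a sign which depends on neither $X$ nor $\beta$. For primitive $\beta$, the theorem is part (4) of \cite[Conj.~1.1]{COT2}, which was verified there for $K3\times K3$ and for the local model $T^*\p^2$. For imprimitive $\beta$, it solves the problem, left open in \cite[\S2.5]{COT2}, of relating $P_{-1,\beta}$ to Gromov-Witten theory. We do not treat the parts of that conjecture with $n\geqslant 0$.

\subsection{Applications}
Let $M_n(X,\beta)$ be the moduli space of one dimensional stable sheaves with $[F]=\beta$ and $\chi(F)=n$. The first application proves \cite[Conj.~2.2 (iii)]{COT1} and extends it to all classes.

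\begin{cor}\emph{(\S\ref{sect appl})}\label{cor desc}
Normalize the universal sheaf $\BF$ of $M_1(X,\beta)$ by $\det\dR\pi_*\BF\cong\oO$. For every $\beta$ and a suitable orientation,
$$n_{2,\beta}=-\int_{[M_1(X,\beta)]^{\vir}}\pi_*\Big(\ch_6(\BF)+\frac1{12}\ch_4(\BF)\,c_2(X)\Big).$$
\end{cor}

The second one removes the primitivity assumption from the computation in \cite[\S3]{COT2}.

\begin{cor}\emph{(\S\ref{sect appl})}\label{cor k3}
Let $X=S\times S'$ be a product of $K3$ surfaces, and let $\beta\in H_2(S,\BZ)$ be effective, of any divisibility. Then $P^t_{-1,\beta}$ is the coefficient of $q^{\beta^2/2}$ in
$$\frac1q\prod_{m\geqslant1}(1-q^m)^{-24}\cdot\Big(24\,q\frac{d}{dq}G_2-24\,G_2-1\Big),\qquad G_2=-\frac1{24}+\sum_{m\geqslant1}\sum_{d|m}d\,q^m.$$
\end{cor}

\subsection{A universal formula for Calabi-Yau 4-folds}
Reduced invariants of $X$ are ordinary invariants of a one parameter family of Calabi-Yau 4-folds. For any family $\xX\to B$ of Calabi-Yau 4-folds, JS pairs with $\chi=-1$ define a homology class $\sP$ on the space of 1-cycles in the fibers. The brackets \eqref{six} and $\langle c_3\rangle_0$ define classes $\sG^1,\ldots,\sG^7$ on the same space. Let $\sG^i_k$ be the image of $\sG^i$ under multiplication of cycles by $k$. There are also \emph{meeting classes}, which count chains of two or three stable maps (\S\ref{sect gw}).

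\begin{thm}\emph{(Theorem \ref{universal})}\label{intro universal}
There are rational numbers $a_i(k)$ such that, for all quasi-projective families of Calabi-Yau 4-folds over a smooth base,
\begin{equation}\label{formula}
\sP=\sum_{k\geqslant1}\sum_{i=1}^7a_i(k)\,\sG^i_k+(\text{a fixed linear combination of meeting classes}).
\end{equation}
\end{thm}

The proof rests on Pardon's discovery \cite{Par} that generic transversality can be achieved for complex structures, by regluing neighbourhoods of curves over an enlarged base. Karpov and Thimm \cite{KT} adapted this to Calabi-Yau 4-folds, and proved the conjectures of \cite{KP,CMT} in genus zero and one. Their generators cover relative dimensions $1$ and $0$, whereas \eqref{formula} lives in relative dimension $-1$. Five further kinds of curves appear there, and the rational curves contribute in codimension two. Regluing, the graph trick and the induction on multiplicities are taken from \cite{Par}, and plumbing of nodal curves is used in \cite{KT}. We prove the versions we need. Instead of computing Pardon's Grothendieck group, we show that away from a locus of the expected dimension, stable maps are pulled back from a stack of curves with vector bundles.

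\subsection{Determination of the coefficients}
Meeting classes vanish in the reduced theory, and we do not compute their coefficients. To find $a_1,\ldots,a_6$ we use the local curves
$$\Tot_{\p^1}\big(\oO(-2)\oplus\oO(l)\oplus\oO(-l)\big),\qquad l=0,1,2,3,$$
and multiple fiber classes on $K3\times K3$. For odd $l$, the Gromov-Witten invariants alternate in sign with the degree, while the pair invariants vanish outside degree two. This determines all the coefficients up to a common scalar, which is fixed by a rigid curve of genus two. The constants in \eqref{primitive} are an output of this computation, so we also obtain an independent derivation of them.

\subsection{Notation and convention}
We work over $\BC$, and (co)homology has rational coefficients. We write $H_d(Y)$ for Borel-Moore homology in real degree $2d$. The letter $\pi$ denotes the projection from a universal family to its base. We write $\kappa=\pi_*c_2$ for the pushforward of the second Chern class of the target from a universal curve, and $\BD$ for a small disc. On a holomorphic symplectic 4-fold, virtual classes are always the reduced ones.

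\section{Definitions and virtual classes}

\subsection{Gromov-Witten classes}\label{sect gw}
A \emph{Calabi-Yau family} is a separated holomorphic submersion $\xX\to B$ of relative dimension four, with a nowhere vanishing relative 4-form $\Omega$. The base is a complex manifold of dimension $b$, and the fibers need not be compact. Let $\zZ(\xX/B)$ be the Barlet space of non-zero effective compact 1-cycles in the fibers with \emph{connected} support.

The stack $\overline M_{g,l}(\xX/B)$ of non-constant stable maps is proper over $\zZ(\xX/B)$. It has a virtual class of dimension $b+1-g+l$, compatible with base change and with open embeddings of families \cite{BF,Par}. We impose the insertions in \eqref{six}, or $c_3$ in genus zero, using $T_{\xX/B}$ and the relative diagonal. Pushing forward by $(f\colon D\to\xX)\mapsto k\,f_*[D]$ gives
$$\sG^i_k\in H_{b-1}(\zZ(\xX/B)),\qquad 1\leqslant i\leqslant 7,\quad k\geqslant1.$$
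Next take a chain of non-constant stable maps $f_v\colon D_v\to\xX$, consecutive ones being glued at markings. Choose weights $k_v\geqslant 1$, and push the virtual class forward by $\sum k_vf_{v*}[D_v]$. The \emph{meeting classes} in $H_{b-1}(\zZ(\xX/B))$ are those given by
\begin{itemize}
\item genera $(0,0)$, with $\kappa$ or the class $\psi$ at the gluing point inserted on one vertex,
\item genera $(1,0)$ or $(0,0,0)$, with no insertion.
\end{itemize}
The $\sG^i_k$ and the meeting classes are called \emph{basic classes}. After gluing the markings at which a diagonal is imposed, each comes from a stack of maps with connected nodal domain.

The \emph{height} of a cycle $\sum m_iC_i$, with distinct integral $C_i$, is $\sum m_i^2$. If $C_i$ specializes to $\sum_j a_{ij}C_j'$, the new multiplicities are $\sum_ia_{ij}m_i$. So the height can only increase under specialization, and it stays the same exactly when the $C_i$ specialize to distinct integral curves. The \emph{height} of a basic class is $\sum k_v^2$, which is $k^2$ for $\sG^i_k$. Such a class is supported on cycles of at least that height. Equality holds exactly when the cycles $f_{v*}[D_v]$ are distinct integral curves. In particular, the sum in \eqref{formula} is locally finite.

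\subsection{Stable sheaves and pairs in families}\label{sect dt}
Let $F$ be a compactly supported one dimensional sheaf with $\chi(F)=-1$. For any polarization, $F$ is stable if and only if
\begin{equation}\label{stable}
\chi(F')<0\quad\text{for every subsheaf } 0\neq F'\subseteq F.
\end{equation}
This condition makes sense in a Calabi-Yau family. Stable sheaves are simple, so they have an analytic moduli space $M\to B$ \cite{KO}. It has a universal sheaf $\BF$ because $\chi=-1$. Locally on $\zZ(\xX/B)$, they are sheaves on a fixed thickening of the universal support, which is a projective family of curves. Hence $M$ is Hausdorff and proper over $\zZ(\xX/B)$.

The Atiyah class \cite{BuF} gives a relative obstruction theory with tangent complex $\tau^{[0,2]}(\dR\hH om_\pi(\BF,\BF)[1])$, which is self-dual by Serre duality. We orient it using \cite[Thm.~1.1, \S1.2.3, \S5]{Ka1}. That work shows that compactly supported perfect complexes with $c_2-c_1^2=0$, on an analytic Calabi-Yau 4-fold with $H^3_c(-,\BZ)=0$, have a canonical orientation. It is compatible with open embeddings and with families. A compact curve has arbitrarily small neighbourhoods with $H^3_c=H^4_c=0$. So $M$ has an orientation compatible with base change and open embeddings.

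Virtual classes for Pandharipande-Thomas pairs in analytic families are constructed in \cite{Ka2}. We need them for $M$, and explain how the construction of Oh and Thomas applies. The first point is a form of the gauge theoretic argument attributed to Thomas in \cite{BKP}.

\begin{lem}\label{isotropy}
The Serre quadratic form vanishes on the reduced intrinsic normal cone of $M/B$.
\end{lem}
\begin{proof}
Points of the cone are obstruction classes of curvilinear extensions \cite[Prop.~4.7]{BF}. So let $B=\BD$ have coordinate $\epsilon$, let $F$ be deformed modulo $\epsilon^n$, and let $o\in\Ext^2(F,F)$ be the next obstruction. Shrink the central fiber to a neighbourhood $V$ of the support with $H^4_c(V)=0$. We view the family as a complex structure on $V$ depending on the formal parameter $\epsilon$.

Represent the deformed sheaf by a flat $\bar\partial$-superconnection $A$ modulo $\epsilon^n$ on a graded smooth vector bundle \cite{Bl}. Off the support it is acyclic. There a unipotent gauge transformation identifies it with the cone of the identity,
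$$\begin{pmatrix}\nabla&1\\-\nabla^2&-\nabla\end{pmatrix},$$
of a graded bundle with a $(0,1)$-connection $\nabla$. Cutting off the gauge transformation, we may assume that $A$ has this form outside a compact set. The matrix is flat for any connection $\nabla$. Hence $A$ is, modulo $\epsilon^n$, the $(0,*)$-part of a superconnection $\mathbb{A}$ of total degree one which is defined to all orders in $\epsilon$ and flat outside a compact set.

The $(0,*)$-part of $\mathbb{A}^2$ is $\epsilon^n\tilde o+O(\epsilon^{n+1})$, where $\tilde o$ is a compactly supported representative of $o$. The 4-form $\str(\mathbb{A}^4)$ is closed with compact support, and $H_c^4(V)=0$. Since $\Omega_\epsilon$ is closed,
$$0=\int_V\str(\mathbb{A}^4)\wedge\Omega_\epsilon=\epsilon^{2n}\int_V\str(\tilde o^2)\wedge\Omega_0+O(\epsilon^{2n+1}).$$
The last integral is the Serre pairing of $o$ with itself.
\end{proof}

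The second point is the lack of global resolutions. Given a compact set $K\subseteq M$, choose a smooth map $\rho\colon M\to\BC^N$ whose components include, near each point of $K$, the conjugates of local coordinates. Then $|y-\rho(x)|^2$ is strictly plurisubharmonic near the graph of $\rho|_K$. Let $\phi$ be a bump function equal to one on $K$ and supported near $K$. For small $\epsilon$,
$$\{(x,y)\in M\times\BC^N:\ |y-\rho(x)|^2<\epsilon\,\phi(x)\}$$
is Stein, and it is a ball bundle over a neighbourhood of $K$.

After pulling back to this space and shrinking, the tangent complex has a self-dual resolution $T\to E\to T^\vee$ as in \cite[Prop.~4.1]{OT1}. The intrinsic normal cone gives a cone $C\subseteq E$. By Lemma \ref{isotropy}, the projection from $C$ to a positive real form $E_+$ of $E$ vanishes only on the zero section. Capping $[C]$ with the Thom class of $E_+$ gives a class near $K$. It is independent of the resolution by the argument of \cite[\S4]{OT1}, and two ball bundles are compared on their fiber product, which is again Stein. As $K$ grows, we get
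$$[M]^{\vir}\in H_{b+1}(M).$$
This class is local on $M$. It commutes with base change by Vistoli's rational equivalence of cones. For quasi-projective families it is the class of \cite{OT1,Pa1}, by \cite{OT2}.

A JS pair with $\chi=-1$ is a stable sheaf with a non-zero section. Their moduli space $p\colon P\to M$ is the virtual projective bundle of $\dR\pi_*\BF$, of relative virtual dimension $-2$. Set $[P]^{\vir}=p^![M]^{\vir}$, and let $\sP\in H_{b-1}(\zZ(\xX/B))$ be its pushforward. By the Thom-Porteous formula,
\begin{equation}\label{porteous}
p_*[P]^{\vir}=c_2(-\dR\pi_*\BF)\cap[M]^{\vir}.
\end{equation}

\subsection{Reduced classes}\label{sect red}
Let $X$ be projective and holomorphic symplectic. Define $\xi\in H^1(T_X)$ by $\xi\lrcorner\,\sigma=\omega$. As deformations of $X$ are unobstructed, there is a family $X_\BD\to\BD$ of holomorphic symplectic manifolds with Kodaira-Spencer class $\xi$.

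\begin{lem}\label{twistor}
For the family $X_\BD$, the degrees of $\sP$ and of $\sG^i_1$ $(i\leqslant 6)$ in class $\beta$ are $P^{\mathrm{JS}}_{-1,\beta}$ and $G^i_\beta$. The classes $\sG^7_k$ and all meeting classes vanish.
\end{lem}
\begin{proof}
The period $\int_\beta\sigma_\epsilon$ has a simple zero at $\epsilon=0$, since $\omega\cdot\beta\neq0$. It vanishes on every moduli space of maps or sheaves in class $\beta$. So these spaces lie scheme theoretically over $0\in\BD$. For stable maps, the class of the family is the reduced class, as in \cite{MP,Ob}. A meeting class is a Gysin pullback, along a diagonal of $X_\BD$, of a product of classes lying over $0$. It therefore contains the factor $e(T_0\BD)=0$. Also $c_3(X)=0$.

Let $I$ be a one dimensional sheaf $F$, or a complex $(\oO_X\to F)$. Consider
\begin{equation}\label{uv}
u=\xi\lrcorner\At(I),\qquad v=\sigma^{-1}\lrcorner\At(I)^2\qquad\text{in }\Ext^2(I,I).
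\end{equation}
The Serre pairings $(u,u)$, $(u,v)$, $(v,v)$ are contractions of $\ch_2(I)$, $\ch_3(I)$, $\ch_4(I)$ (cf.~\cite[\S9]{KiP}). Thus $(u,u)=0$, and $(u,v)$ is a non-zero multiple of $\omega\cdot[F]$. Lift $u,v$ to continuous sections of $E$, by patching local holomorphic lifts. They span a trivial non-degenerate plane $\Pi$. Pairing with $u$ or $v$ is a cosection, so the reduced cone $C$ of the moduli space on $X$ lies in $\Pi^\perp\cong u^\perp/u$ \cite{KL}. The reduced class of \cite{KiP} is $[C]$ capped with the Thom class of $(\Pi^\perp)_+$. The cone relative to $\BD$ is $C\times\BC u$, and $\BC u$ projects isomorphically onto $\Pi_+$. So the class of the family is the reduced class.

Finally, Park's pullback formula \cite[\S2, \S4]{Pa1} identifies $p^![M]^{\vir}$ with the class defined by the obstruction theory $\dR\hH om_\pi(\mathbb{I},\mathbb{I})_0$ of the universal complex $\mathbb{I}=(\oO\to\BF)$. We apply it relative to $\BD$. These relative obstruction theories involve only the first order neighbourhood of $X$, so they are algebraic. Irreducibility of $\beta$ serves in \emph{loc.~cit.} to identify the pair space with the virtual projective bundle, which for JS pairs holds by definition.
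\end{proof}

The description by a Thom class also shows that $P^t_{-1,\beta}\in\BZ$ (see \cite{Sa}).

\subsection{Independence of the chamber}
The complexes $\dR\hH om_\pi(\mathbb{I},\mathbb{I})_0$ and $\dR\hH om_\pi(\BF,\BF)$ differ by a shift of $\dR\pi_*\BF$ and its dual. So the orientation for sheaves orients all stacks of pairs at once. General wall-crossing formulae for Calabi-Yau 4-folds are proved in \cite{BKLT}. In the reduced theory we need only a vanishing.

\begin{prop}\label{wall}
For these orientations, $P^t_{-1,\beta}$ does not depend on the generic $t>-1/(\omega\cdot\beta)$.
\end{prop}
\begin{proof}
Let $t_0>-1/(\omega\cdot\beta)$ be a wall. By the GIT construction in \cite{CT}, the stack of $Z_{t_0}$-semistable pairs is $[R/G]$, where $G$ is a projective linear group and $R$ is the semistable locus of a projective $G$-scheme. This stack is open in the stack of complexes with trivial determinant. The adjacent moduli spaces $P^\pm$ are the quotients for nearby linearizations $L_\pm$. On $[R/G]$ the obstruction theory gives an oriented orthogonal bundle $E$ with an isotropic cone $C$ \cite[\S5]{Pa2}.

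We use a master space with flags, following \cite{Th,Mo}. Twist $L_\pm$ by a small generic ample class $\eta$ on the flag variety $\mathrm{Fl}$ of $G$. After clearing denominators, let $\mathbb{M}$ be the GIT quotient stack of the bundle $\p(L_+\oplus L_-)$ over the product with $\mathrm{Fl}$. Up to conjugacy, only finitely many maximal tori of stabilizers, and weights of $L_\pm$ on them, occur. So for generic $\eta$ no torus fixes a semistable point. Thus $\mathbb{M}$ is a proper Deligne-Mumford stack with a $\BC^*$-action and an invariant smooth map to $[R/G]$. Its fixed locus consists of $\mathrm{Fl}$-bundles over $P^\pm$, which are divisors with opposite normal weights, and of a locus $\mathbb{M}_0$ on which the pairs are non-trivially graded.

Pull back $E$ and $C$ to $\mathbb{M}$, form the reduced class as in \S\ref{sect red}, and cap with $e(T_{\mathrm{Fl}})$. The result $\gamma$ is an equivariant class of dimension one, so its equivariant degree is zero. In the localization formula, the two divisors contribute a non-zero multiple of $P^{+}_{-1,\beta}-P^-_{-1,\beta}$. Embed $\mathbb{M}$ equivariantly in a smooth Deligne-Mumford stack $A$, with fixed locus $\iota\colon A_0\to A$. The contribution of $\mathbb{M}_0$ is $\iota^!\gamma/e(N_\iota)$. We show that $\iota^!\gamma$ vanishes on $\mathbb{M}_0$.

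There we have $I=(\oO_X\to F_0)\oplus F'[-1]$ with $F'\neq0$. Also $F_0\ne0$, since $s\neq0$ for $t_0>-1/(\omega\cdot\beta)$. The classes \eqref{uv} of the two summands span a trivial non-degenerate bundle $\Pi'\supset\Pi$ of rank four. Vistoli's equivalence gives $\iota^![C_{\mathbb{M}/A}]=[C_{\mathbb{M}_0/A_0}]$ over $\mathbb{M}_0$, as in \cite{GP}. Every cosection defined on $\mathbb{M}_0$ vanishes on the reduction of the latter cone \cite{KL}. Hence $\iota^![C]$ is supported in $\Pi'^\perp$. The complement of $\Pi'^\perp$ in $\Pi^\perp$ is a trivial non-degenerate plane, so the cap product with the Thom class of $(\Pi^\perp)_+$ is zero.
\end{proof}

\section{Ideal families}

\subsection{Existence}
Let $\Bun$ be the smooth stack of connected nodal curves $C$ with a rank three bundle $N$ and an isomorphism $\det N\cong\omega_C$. By adjunction, a connected nodal curve in a fiber of a Calabi-Yau family, with its normal bundle, gives a point of $\Bun$.

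\begin{defi}\label{ideal}
An ideal family is a Calabi-Yau family together with an open subset $\zZ\subseteq\zZ(\xX/B)$, such that the support $C\subset X=\xX_y$ of each cycle in $\zZ$ satisfies:
\begin{enumerate}
\item[(a)] the Kodaira-Spencer map $T_yB\to H^1(C,T_X|_C)$ is surjective,
\item[(b)] if $C$ is nodal, the map from the relative Douady space $\hH$ to $\Bun$ is smooth at $C$.
\end{enumerate}
\end{defi}

\begin{prop}\label{unfold}
Let $K\subseteq\zZ(\xX/B)$ be compact, and suppose that the supports of its cycles are covered by two Stein open subsets $U_0,U_1\subseteq\xX$. Then there is a Calabi-Yau family over some $B\times\BD^m$ which is ideal near $K$, and whose restriction to $B\times0$ is a neighbourhood of these supports in $\xX$.
\end{prop}
\begin{proof}
Fix open sets $V_i\Subset U_i$ which still cover the supports. Relative 2-forms $\alpha_1,\ldots,\alpha_m$ on $U_0\cap U_1$ give divergence free vertical vector fields $v_i=\Omega^{-1}(d\alpha_i)$. For small $s\in\BD^m$, glue $V_0$ to $V_1$ by $\exp(s_1v_1)\circ\cdots\circ\exp(s_mv_m)$. This gives a Calabi-Yau family (see \cite[\S2.2]{KT} for separatedness). The Kodaira-Spencer cocycle of $\partial/\partial s_i$ is $\Omega^{-1}(d\alpha_i(s))$, where $\alpha_i(s)$ is $\alpha_i$ transported by some of the flows.

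Let $W$ be the subspace defined by the cube of the ideal of the reduced universal support of the new family. We first bound its fibers over $K$ independently of the $\alpha_i$. Take a chart $(x,y)\in\BD\times\BD^3$ inside $V_0$ or $V_1$ in which the cycles $z$ under consideration are finite over the $x$-disc. For a linear form $\ell$, consider $\prod\ell(y-y(q))$, where $q$ runs with multiplicity through the points of $z$ over $x$. These functions are holomorphic in $(x,y,z)$, and their common zero set is the universal support. If $J_z$ is the ideal they generate for given $z$, then $W_z\subseteq V(J_z^3)$. For $z\in K$ the ideal $J_z$ does not depend on the $\alpha_i$. By the Nullstellensatz and compactness, a fixed thickening $W'$ of the original universal support satisfies $W_z\subseteq W'_z$ for all $z\in K$.

By Cartan's Theorem B, 2-forms on $U_0\cap U_1$ generate $H^1(W'_z,\Omega^2_{\xX/B})$. These groups are the fibers of a coherent sheaf, so finitely many $\alpha_i$ suffice for all $z\in K$. With this choice, the $\alpha_i(s)$ generate $R^1\pi_*(\Omega^2|_W)$ along $K$, and hence near $K$. So they generate $H^1(\Omega^2_X/I_C^3\Omega_X^2)$ for the support $C\subset X$ of every cycle near $K$. Therefore the image of the Kodaira-Spencer map in $H^1(T_X/I_C^2T_X)$ contains every class of the form $\Omega^{-1}(d\alpha)$.

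Classes in $H^1$ of a coherent sheaf on $C$ are represented by cocycles on small annuli in the smooth locus. On an annulus every section of $\Omega^3_X|_C$ is the restriction of an exact form, because each monomial 3-form contains a conormal factor. This proves (a).

For nodal $C$, (a) implies that $\hH$ is smooth and that the nodes can be smoothed independently in $\hH$. An equisingular tangent vector of $\Bun$ is represented by fiberwise linear divergence free vector fields on $N$ over annuli. In volume preserving tubular coordinates these correspond to closed, hence exact, 3-forms. So modulo $I_C^2T_X$ and a coboundary, they form a Kodaira-Spencer cocycle. The corresponding first order deformation of $X$ contains the required deformation of $(C,N)$. This proves (b).
\end{proof}

The hypothesis holds when $K$ is a point. Indeed, a compact curve is the union of a finite set and a Stein curve, and Stein subvarieties have Stein neighbourhoods \cite{Siu}.

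\subsection{Curves in an ideal family}
Fix an ideal family. We call a cycle in $\zZ$ \emph{good} if its support $C$, with normal bundle $N$, is one of the following:
\begin{itemize}
\item $C\cong\p^1$, and $N$ is $\oO\oplus\oO(-1)^{2}$ or $\oO^{2}\oplus\oO(-2)$,
\item $C$ is a nodal chain of two $\p^1$'s, and $N\cong\oO\oplus\oO(-1,0)\oplus\oO(0,-1)$,
\item $C$ is smooth of genus one, $N$ is semistable, and no Jordan-H\"older factor of $N$ is torsion of order at most $k$, where $k$ is the multiplicity of the cycle.
\end{itemize}
Let $\uU\subseteq\zZ$ be the set of good cycles, and $\yY=\zZ\setminus\uU$.

\begin{lem}\label{types}
Outside a subset of dimension at most $b-2$, the cycles in $\yY$ have supports of the following kinds, each of which occurs in dimension $b-1$:
\begin{enumerate}
\item[(G)] a smooth curve of genus two,
\item[(T$_j$)] a smooth curve of genus one and multiplicity $k$, whose normal bundle is semistable with a Jordan-H\"older factor of order $j\leqslant k$,
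\item[(N)] an irreducible rational curve with one node,
\item[(ER)] smooth curves of genus one and zero meeting in a node,
\item[(RRR)] a nodal chain of three $\p^1$'s.
\end{enumerate}
\end{lem}
\begin{proof}
Let $f\colon C'\to C$ be a partial normalization of a support. By (a), $T_yB$ surjects onto $H^1(C',f^*T_X)$. So maps from $C'$ to the fibers form, near $f$, a manifold of dimension $b+4(1-p_a(C'))$.

Take for $C'$ the seminormalization. Let its components have genera $g_i$, and let its singular points $q$ have $r_q\geqslant2$ branches. Such curves form a stack of dimension $\sum(3g_i-3)+\sum r_q$. Since $1-p_a(C')=\sum(1-g_i)-\sum(r_q-1)$, the supports with these data vary in dimension
$$b+1-p_a(C')-\sum_q(2r_q-3).$$
This is at most $b-2$ unless $C'$ is nodal and $p_a(C')+\#\{\text{nodes}\}\leqslant2$. If $C'$ is nodal and $C'\neq C$, then $df$ kills a tangent vector. So $f$ factors through the curve obtained by pinching this vector. The choice of the vector depends on one parameter and $p_a$ increases by one, so the dimension drops by three.

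This leaves smooth rational curves in dimension $b+1$, smooth genus one curves and chains of two $\p^1$'s in dimension $b$, and (G), (N), (ER), (RRR) in dimension $b-1$. Now use (b). The excluded normal bundles have codimension three on $\p^1$, and codimension two on a chain of two $\p^1$'s. In genus one, unstable bundles have codimension three and (T$_j$) is a divisor.
\end{proof}

A \emph{type} $\tau$ is one of these five kinds together with the multiplicities of the components. Let $\fT_j\subset\Bun$ be the locus of semistable bundles on smooth genus one curves having a Jordan-H\"older factor of order $j$. It is irreducible, since such a factor is a subbundle and the modular curve $Y_1(j)$ is connected. For type (T$_j$) we further require $(C,N)$ to be a smooth point of $\bigcup_{i\leqslant k}\fT_i$. Then the cycles of type $\tau$ form a manifold $S_\tau$ of dimension $b-1$.

\subsection{Maps and pairs over good cycles}

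\begin{lem}\label{good}
\begin{enumerate}
\item No JS pair with $\chi=-1$ has a good cycle.
\item Let $z$ be good with support $C$, and let $f\colon D\to C$ be a surjection from a connected nodal curve with $f_*[D]\leqslant z$. Then the cone of $\dR\Gamma(C,N)\to\dR\Gamma(D,f^*N)$ is concentrated in degree one.
\item Let $\cC\to\hH$ be the universal curve. At such a map $f$, the morphism from the stack of maps to the fibers of $\cC/\hH$ to the stack of maps to the fibers of $\xX/B$ is an open embedding.
\item $\uU$ is open, and $\yY$ is a closed analytic subset of $\zZ$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The image of the section is $\oO_W$ for a subscheme $W$ supported on $C$, and $\chi(\oO_W)<0$ by \eqref{stable}. But $\oO_W$ is filtered by quotients of the bundles $\Sym^iN^\vee$. In genus zero these are globally generated, and in genus one they are semistable of degree zero. In both cases all their quotients have $\chi\geqslant0$.

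(2) We need a bijection on $H^0$ and an injection on $H^1$. For smooth $C$ the injection follows from the trace map, and for the chain $H^1(C,N)=0$. In genus zero, the pullbacks of the non-trivial summands of $N$ have no sections, since $D$ is connected and $f$ is surjective. In genus one, let $L$ be a Jordan-H\"older factor of $N$. If $f^*L$ has a non-zero section, then it is trivial. Taking the norm from a component of $D$ shows that $L$ has order at most $k$, which is excluded.

(3) The cone in (2) is the cone of the induced map of virtual tangent complexes. So the morphism is bijective on tangent spaces and injective on obstruction spaces, hence \'etale. It is injective and preserves automorphism groups, because $C$ is the image of $f$.

(4) Every connected cycle near $z$ is the cycle of a connected stable map of bounded genus. Stable maps are proper over $\zZ$, so (3) shows that such a cycle is supported on a small deformation of $C$, and is good. Finally, $\yY$ is constructible and closed.
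\end{proof}

Let $\fB$ be the disjoint union of the following smooth stacks of curves with bundles and multiplicities:
\begin{itemize}
\item $\fB^0_k$: the three good pairs $(C,N)$ of genus zero, with multiplicity $k$ on all components,
\item $\fB^0_{k_1,k_2}$ for $k_1<k_2$: the good chain of two $\p^1$'s, with these multiplicities,
\item $\fB^1_k$: smooth genus one curves of multiplicity $k$, with \emph{any} semistable $N$.
\end{itemize}
By Lemma \ref{good}, $\uU$ is locally homeomorphic to $\hH$ or to its divisor of nodal curves. With this manifold structure, Definition \ref{ideal} (b) gives a smooth map $\nu\colon\uU\to\fB$.

\subsection{Deformations of germs}
A \emph{germ of type $\tau$} is a germ of a Calabi-Yau 4-fold along the support of a cycle of type $\tau$.

\begin{lem}\label{germs}
\begin{enumerate}
\item Two germs of type $\tau$ are joined by a chain of holomorphic families of germs of type $\tau$ over connected bases.
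\item Two Calabi-Yau deformations of a germ of type $\tau$, over $(B_1,0)$ and $(B_2,0)$, are the restrictions of one deformation over $(B_1\times B_2,0)$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose a finite subset of $C$ which contains the nodes and meets each component. Near each of its points, take coordinates in which $C$ is the first axis or the union of the first two. The complement of small closed neighbourhoods of these points in $C$ is a smooth Stein curve $C^\circ$. A neighbourhood of it is isomorphic to a neighbourhood of $C^\circ\times0$ in $C^\circ\times\BC^3$. In each chart, replace the last coordinate by the integral of the density of $\Omega$ in that direction. Then $\Omega$ is constant in the normal directions. So the germ is glued from standard charts by volume preserving maps $\varphi$, defined near annuli.

(1) Conjugate $\varphi$ by scaling of the three normal directions, with parameter $\lambda$. This preserves the volume, and the gluing becomes linear at $\lambda=0$. For smooth $C$, the pair $(C,N)$ is unchanged and the limit is $\Tot(N)$. The pairs $(C,N)$ of type (G) or (T$_j$) form a connected smooth stack. For nodal $C$, the limit is determined by the pointed normalization, a rank three bundle on it with canonical determinant, and local coordinates and unimodular frames at the marked points. Any two such sets of data are joined by holomorphic families.

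(2) After shrinking, a deformation is trivial on each Stein chart, and the same integration makes the trivialization volume preserving. So the two deformations are given by gluing maps $\varphi_1(y_1)$ and $\varphi_2(y_2)$ with $\varphi_i(0)=\varphi$. Glue by $\varphi_1(y_1)\,\varphi^{-1}\varphi_2(y_2)$.
\end{proof}

\section{The universal formula}

\subsection{Cohomology of $\fB$}
We stratify $\fB$ by the topological type of $C$ and the multiplicities. Only $\fB^0_k$ has two strata, of heights $k^2$ and $2k^2$. On the universal curve, $c_i$ denotes the Chern class of the sum of $N$ and the tangent complex of $C$.

\begin{lem}\label{cohomology}
\begin{enumerate}
\item Open unions of genus zero strata have no odd cohomology.
\item On a stratum of smooth rational curves, $H^4$ is spanned by $\kappa^2$, $\pi_*(\psi c_2)$, $\pi_*\psi^3$, $\pi_*c_3$.
\item On a stratum of chains, $H^2$ is spanned by the two classes $\psi$ at the node and the classes $\kappa$ of the two components.
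\item $H^1(\fB^1_k)=0$, and $H^2(\fB^1_k)$ is spanned by $\kappa$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) Each component is a finite union of classifying stacks of linear algebraic groups.

(2), (4) Consider the stack of all $(C,N)$ in $\Bun$ with $C$ smooth of genus $0$ or $1$. Our strata are open in it with complement of codimension three, so we may compute there. It fibers over the stack of smooth curves. By \cite{AB}, the cohomology of the fiber is freely generated by the K\"unneth components of $c_2(N)$ and $c_3(N)$. In genus zero the base is $B\mathrm{PGL}_2$, whose cohomology is generated by $\pi_*\psi^3$. In genus one the base has no cohomology in degrees one and two.

(3) The stratum is the classifying stack of a group of rank four. The rational characters of a maximal torus are spanned by the two classes $\psi$ and the weights at the node of $\oO(-1,0)$ and $\oO(0,-1)$. Modulo the former, the latter are the two classes $\kappa$.
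\end{proof}

\subsection{Framed classes}
A class in $H_{b-1}(\zZ)$ which vanishes on $\uU$ comes from a cycle on $\yY$, but this cycle is not unique. We remove the ambiguity by working with chains.

Let $\mathbf{C}(Y)$ be the complex of Borel-Moore chains of a stack $Y$, that is, derived sections of its dualizing complex, taken in the derived $\infty$-category. Proper pushforward, smooth pullback, Gysin maps and cap products act on these complexes with their usual compatibilities, and pullback to a vector bundle stack is an equivalence (cf.~\cite{Kh}). A \emph{framed class} is an element of the homology $\widetilde H$, in real degree $2(b-1)$, of the homotopy fiber product
$$\mathbf{C}(\zZ)\times_{\mathbf{C}(\uU)}\mathbf{C}(\fB).$$
The second map is $\nu^*$, and the grading on each component of $\fB$ is shifted accordingly. Thus a framed class consists of a cycle on $\zZ$, a cycle on $\fB$, and a homology between their pullbacks to $\uU$.

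The fiber of the projection to $\mathbf{C}(\fB)$ is $\mathbf{C}(\yY)$. The odd cohomology groups of $\fB$ which enter the long exact sequence vanish by Lemma \ref{cohomology}. So we have an exact sequence
\begin{equation}\label{exact}
0\to H_{b-1}(\yY)\to\widetilde H\to\prod_kH^4(\fB^0_k)\times\prod_{k_1<k_2}H^2(\fB^0_{k_1,k_2})\times\prod_kH^2(\fB^1_k).
\end{equation}
By Lemma \ref{types}, an element of the first group is an honest cycle. It is determined by its multiplicities along the components of the $S_\tau$. The same holds if we shrink $\zZ$, and replace $\fB$ by an open union of strata containing $\nu(\uU)$.

By Lemma \ref{good} (1), $\sP$ is canonically a class on $\yY$, and hence a framed class.

\begin{prop}\label{framing}
Every basic class lifts to a framed class, whose component on $\fB$ is independent of the ideal family. The lifts commute with open embeddings, and with Gysin pullback to any submanifold $B_1\subset B$ over which the family is again ideal.
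\end{prop}
\begin{proof}
Let $M\to\zZ$ be the stack of maps defining the class. Let $\fM$ be the corresponding stack of surjective maps to the fibers of the universal curve, over the open part of $\Bun$ which underlies $\fB$. We call it the \emph{model}. Taking the weighted cycle gives a proper map of topological stacks $\fM\to\fB$. By Lemma \ref{good} (3), $M_\uU$ is open in $\hH\times_{\Bun}\fM$. In particular it is smooth over $\fM$, and topologically $M_\uU=\uU\times_\fB\fM$.

The cones in Lemma \ref{good} (2) define a vector bundle $Q$ on $M_\uU$, which comes from the model. In genus one we must extend it over the divisors $\fT_j$. Let $C'\to C$ be the largest connected \'etale cover through which $f$ factors, which is locally constant in families. Put $Q=H^1(D,f^*N)/H^1(C',N)$. Since $\pi_1(D)\to\pi_1(C')$ is surjective, a non-trivial line bundle of degree zero on $C'$ stays non-trivial on $D$. By the Jordan-H\"older filtration, the cone of $\dR\Gamma(C',N)\to\dR\Gamma(D,f^*N)$ is then concentrated in degree one for all semistable $N$. So $Q$ is a vector bundle on $\fM$. Over $\uU$ it is the previous one, as $\dR\Gamma(C',N)=0$ there.

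For the component on $\fB$, take the virtual class of $\fM$, cap it with $e(Q)$ and the insertions, and push forward.

To compare the two components, let $\mathfrak{C}\subseteq\fE$ be the intrinsic normal cone of $M$ in its obstruction bundle stack. Let $\fE'$ be the obstruction bundle stack of $M_\uU$ regarded as a space of maps to $\cC/\hH$. We have
$$\mathfrak{C}|_\uU\subseteq\fE',\qquad 0\to\fE'\to\fE|_\uU\to Q\to0.$$
The obstruction bundle stack of $\fM/\Bun$ pulls back to that of $M_\uU/\hH$. The latter is a $T_\hH$-torsor over $\fE'$, and the cones correspond under these smooth maps. Likewise, $T_{\xX/B}|_\cC$ is an extension of $N$ by the tangent complex of $\cC/\hH$. Multiply both extension classes by $\lambda\in[0,1]$. At $\lambda=1$ we have the data defining the basic class. At $\lambda=0$ we have, up to the torsor above, the pullback of the data on the model. The cone does not change with $\lambda$.

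The fundamental cycle of a cone lies in the top degree of its chain complex, so it is unique up to a contractible choice. Hence the fundamental cycles on $M$, on $M_\uU\times[0,1]$ and on $\fM$ define a canonical class in the homotopy fiber product. Apply to it the inverse of pullback to the vector bundle stacks, the cap product with the insertions, and the proper pushforward. This is the lift.

It is local by construction. For $B_1\subset B$, the manifold $\uU$ is transverse to $B_1$, because its fiber over $B_1$ is smooth of the expected dimension. So Gysin pullback acts on framed classes, as the identity on $\fB$. The usual proof of base change \cite{KKP} uses the family of cones over $\p^1$ given by the double deformation space. Both $M_\uU$ and its restriction to $B_1$ are smooth over $\fM$. Therefore over $\uU$ this family corresponds, under smooth maps of vector bundle stacks as above, to the constant family on the model. Its fundamental cycle thus lifts in the same way, and gives the equality of framed classes.
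\end{proof}

We need one more kind of framed class. For $j\leqslant k$, the image of $\nu$ misses $\fT_j\subset\fB^1_k$. So there is a framed class $\Theta_{j,k}$ which is zero on $\zZ$ and equals $[\fT_j]$ on $\fB^1_k$. We give it height $k^2$.

\subsection{The formula for ideal families}

\begin{prop}\label{ideal formula}
There are coefficients for which \eqref{formula} holds in $H_{b-1}(\zZ)$ for all ideal families, with $a_1(1)=\pm1$.
\end{prop}
\begin{proof}
Let $\delta$ be a finite linear combination of $\sP$, framed basic classes and classes $\Theta_{j,k}$. Suppose that in every ideal family, $\delta$ vanishes when $\zZ$ and $\fB$ are restricted to height less than $h$. We will subtract classes of height $h$ so that it vanishes in height at most $h$. Starting from $\delta=\sP$, this proves the formula, as the $\Theta_{j,k}$ are zero on $\zZ$. From now on, we restrict $\zZ$ and $\fB$ to height at most $h$.

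\medskip\noindent\textbf{Step 1: the component on $\fB$.}
It is pushed forward from the strata of height $h$. On these strata, the models of basic classes of height $h$ involve only maps of degree one. For $\sG^2_k$ on $\fB^1_k$, the model is the universal curve and $Q=0$, so we obtain $\kappa$. In the same way, $\sG^3_k,\sG^5_k,\sG^6_k,\sG^7_k$ give the classes in Lemma \ref{cohomology} (2), and the meeting classes of genera $(0,0)$ give those in Lemma \ref{cohomology} (3). These genus zero classes vanish on $\fB^1_k$.

So by subtracting first a multiple of $\sG^2_k$, and then genus zero classes, we can kill the component on $\fB$. We call this \emph{correcting} a class. By \eqref{exact}, a corrected class is a cycle on $\yY$, and its multiplicities in height less than $h$ vanish. We replace $\delta$ by its correction.

\medskip\noindent\textbf{Step 2: multiplicities are universal.}
Order the finitely many types of height $h$ compatibly with the list in Lemma \ref{types}. Suppose that $\delta$ has multiplicity zero on the types before $\tau$, in all ideal families. We claim that its multiplicity along $S_\tau$ is a constant, independent of the family.

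A specialization which preserves the height preserves the number of components, their multiplicities and their incidences. It does not increase their geometric genera. So a later type cannot specialize to a cycle $z\in S_\tau$. Thus $\delta=m[S_\tau]$ near $z$, for a number $m$ which is locally constant on $S_\tau$. If $B_1\subset B$ is an ideal subfamily through $z$, then $S_\tau$ is transverse to $B_1$. By Proposition \ref{framing} and base change for $\sP$, we get the same $m$ over $B_1$.

By Proposition \ref{unfold}, every germ of type $\tau$ lies in an ideal family. By Lemma \ref{germs} (2) and Proposition \ref{unfold}, any two such families are locally contained in a third. So $m$ depends only on the germ. A holomorphic family of germs is locally contained in an ideal family, so $m$ is locally constant along it. The claim follows from Lemma \ref{germs} (1).

\medskip\noindent\textbf{Step 3: every type occurs.}
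It remains to find, for each $\tau$, a corrected class of height $h$ with multiplicity zero on the earlier types and non-zero multiplicity on $\tau$. Subtracting multiples of these classes in order then kills $\delta$.

To compute a multiplicity at $z$, we may shrink $\zZ$ around $z$ and delete from $\fB$ the strata of height $h$ which are then missed by $\nu$. After this, a basic class of height $h$ whose moduli space is empty near $z$ is zero as a framed class.

\emph{Types} (G), (ER), (RRR). Correct $\sG^1_k$, or the meeting class of genera $(1,0)$ or $(0,0,0)$, with weights given by $\tau$. Near $z\in S_\tau$, its moduli space is smooth of the virtual dimension and covers $S_\tau$ once or twice. The moduli spaces of the correction terms are empty there. Near cycles of earlier type, all these moduli spaces are empty.

\emph{Type} (T$_j$). Write $[\fT_j]=c\,\kappa$ on $\fB^1_k$. The correction of $\Theta_{j,k}$ is $\Theta_{j,k}-c\,\sG^2_k$ plus genus zero classes. It vanishes near type (G). Near a cycle of any type (T$_i$), the genus zero classes can be ignored. On the cycles of height $h$, the map $\nu$ extends across (T$_i$), and so does the framing of $\sG^2_k$, since $Q=0$. So $c\,\sG^2_k$ is the framed class with components $\nu^*[\fT_j]$ and $[\fT_j]$. The multiplicity is therefore $-1$ if $i=j$, and zero otherwise.

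\emph{Type} (N). Correct $\sG^4_k$. Only maps from rational curves occur, so the multiplicities on (G) and (T$_j$) vanish. Near $z\in S_\tau$, the moduli space of $\sG_k^4$ has two disjoint parts. In the first, the markings are the two preimages of the node, and this contributes $2[S_\tau]$. In the second, the markings lie on a contracted component. This part, the correction terms and their framings are defined over the whole space of immersions of $\p^1$, in terms of the normal bundle of the immersion. Here we use the stack of all $(C,N)$ with $C\cong\p^1$, which has the same cohomology in degrees at most four. So these terms are pulled back, also across $z$, from a class which is zero. The multiplicity is $2$.

\medskip
Finally, $a_1(1)$ is the multiplicity of $\sP$ on type (G) with $k=1$. There the space of stable sheaves is the relative Jacobian over $S_\tau$. By Definition \ref{ideal} (a), its relative cone is given by the maximal isotropic subspace $H^1(N)$ of $\Ext^2(F,F)$. So its virtual class is the fundamental class up to sign. The space of pairs is the zero section, which is reduced of codimension two. Hence $a_1(1)=\pm1$.
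\end{proof}

Reversing all orientations if necessary, we assume from now on that $a_1(1)=1$.

\subsection{The formula for algebraic families}

\begin{thm}\label{universal}
With these coefficients, \eqref{formula} holds for every quasi-projective Calabi-Yau family over a smooth base, and for the family $X_\BD$ of \S\ref{sect red}.
\end{thm}
\begin{proof}
Let $Z\subseteq\zZ(\xX/B)$ be the open and closed subset of cycles of a given degree, or of a given class for $X_\BD$. In both cases $Z$ is quasi-projective, and its cycles lie in a quasi-projective closed subspace of $\xX$. Choose an affine space bundle $\Gamma\to Z$ with $\Gamma$ closed in some $\BC^N$, and a continuous section $\rho\colon Z\to\Gamma$. Regard $\Gamma\subseteq Z\times\BC^N$ as a set of cycles in the family $\xX\times\BC^N\to B\times\BC^N$. Its universal support $\cC_\Gamma$ is closed in $\xX\times\BC^N$.

A general hypersurface $H$ of large degree contains no curve of bounded degree. So $\cC_\Gamma\cap H$ is finite over $\Gamma$, and both it and $\cC_\Gamma\setminus H$ are affine. By \cite{Siu}, each has a Stein neighbourhood. Therefore Proposition \ref{unfold} applies to $\rho(K)$, for any compact $K\subseteq Z$.

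Apply Proposition \ref{ideal formula} to the resulting family, and pull back to $0\in\BD^m$. If $\delta\in H_{b-1}(Z)$ is the difference of the two sides of \eqref{formula}, we find that $\delta\times[\BC^N]$ vanishes near $\rho(K)$. Capping with the Thom class of the graph of $\rho$ shows that $\delta$ vanishes near $K$. Borel-Moore homology is dual to cohomology with compact supports, so $\delta=0$.
\end{proof}

Together with Lemma \ref{twistor}, this gives for all projective holomorphic symplectic 4-folds
\begin{equation}\label{reduced formula}
P^{\mathrm{JS}}_{-1,\beta}=\sum_{k\alpha=\beta}\ \sum_{i=1}^6a_i(k)\,G^i_\alpha.
\end{equation}

\section{Local curves and products of $K3$ surfaces}

Put $(e_1,\ldots,e_6)=(3,1,-1,-1,-3,-5)$, and define formal Dirichlet series
$$A_i(x)=\zeta(x-e_i)\sum_{k\geqslant1}a_i(k)\,k^{-x}.$$
We will show that they are constant, and equal to the coefficients in \eqref{primitive}.

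\subsection{Stable maps to local curves}
For $l\geqslant0$, let $L=\oO_{\p^1}(l)$, $K=K_{\p^1}$, and
$$X_l=\Tot_{\p^1}(K\oplus L\oplus L^{-1}).$$
A three dimensional torus preserves the volume form, with tangent weights
$$(s,\ w-s,\ a_0,\ -w-a_0),\qquad(-s,\ w+s,\ a_\infty,\ -w-a_\infty),\qquad a_0-a_\infty=ls,$$
at the two fixed points. The only fixed cycle of degree $k$ is $k[\p^1]$, and this remains true for the subtorus $s=0$. We apply Theorem \ref{universal} to finite approximations of the Borel construction, and localize. Then \eqref{formula} becomes an identity of rational functions in each degree. We only use it modulo $w^2$. The next computation follows Maulik's method for the $A_1$ surface \cite{Ma}.

\begin{lem}\label{local gw}
Modulo $w^2$, the class $\sG^7$ and the meeting classes vanish. For $i\leqslant6$, the value of $\sG^i$ in degree $k$ is
$$(-1)^{kl-1}\,\frac{w}{a_0a_\infty}\,k^{e_i}g_i,$$
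where, with $\kappa=-l(a_0+a_\infty)$ and $r=a_0^2+a_\infty^2$,
$$(g_1,\ldots,g_6)=\Big(\frac{\kappa^2}{1152},\ -\frac{\kappa^2}{24},\ \kappa^2,\ r,\ r+2s^2,\ -2s^2\Big).$$
\end{lem}
\begin{proof}
We use virtual localization \cite{GP}. No denominator vanishes at $w=0$. On an edge of degree $k$, the space $H^1(f^*K)$ has weights $w+js/k$ for $|j|<k$. So each edge contributes a factor $w$. As $c_3$ is divisible by $w$, this proves the first claim. It also shows that only graphs with one edge matter, and that we may set $w=0$ in their remaining factors.

For $l>0$, the space $H^0(f^*L)$ has weights $a_0-js/k$ for $0\leqslant j\leqslant kl$, and $H^1(f^*L^{-1})$ has the negatives of those with $0<j<kl$. Together they contribute $(-1)^{kl-1}/(a_0a_\infty)$, which is also correct for $l=0$. Including $T_{\p^1}$, $K$ and the automorphisms of the edge, we get
$$\langle\,\rangle_{0,k}=(-1)^{kl-1}\frac{w}{k^3a_0a_\infty}.$$
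Let $q\in\{0,\infty\}$, with tangent weight $s_q=\pm s$. By Mumford's relation and $\int_{\overline M_{g,1}}\psi^{3g-2}=1/(24^gg!)$, an unmarked vertex of genus $g$ over $q$ contributes
$$(s\,a_q)^{2g}\int_{\overline M_{g,1}}\frac1{s_q/k-\psi}=\frac{s_q}{k}\cdot\frac1{g!}\Big(\frac{k^3a_q^2}{24\,s_q}\Big)^g.$$
The right hand side is also correct for $g=0$. Since $c_2|_q=-s^2-a_q^2$, we have $\int_{\p^1}c_2=\kappa$, and
$$\langle\,\rangle_{g,k}=\frac1{g!}\Big(-\frac{k^3\kappa}{24}\Big)^g\langle\,\rangle_{0,k}.$$
An insertion of $c_2$ multiplies this by $k\kappa$. This gives $g_1,g_2,g_3$. In genus zero, an insertion $\psi^j\gamma$ multiplies $\langle\,\rangle_{0,k}$ by $\sum_q\gamma|_q(-s_q/k)^j(k/s_q)$. The diagonal multiplies it by $\sum_qs^2a_q^2(k/s_q)^2$. This gives $g_4,g_5,g_6$.
\end{proof}

\subsection{Pairs on local curves}

\begin{lem}\label{local pairs}
For $l=0$, the class $\sP$ vanishes. For $l>0$ and $s=0$, it vanishes modulo $w^2$ in degree $k$, unless $k=2$ and $l\geqslant3$ is odd. In that case it equals $p_l\,w$ modulo $w^2$, for some $p_l\in\BQ$.
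\end{lem}
\begin{proof}
For $l=0$ there are no pairs, by the proof of Lemma \ref{good} (1). Let $l>0$ and write $a=a_0=a_\infty$. For a stable sheaf $F$, the tautological maps $F\to F\otimes K$ and $F\to F\otimes L^{-1}$ vanish, because they lower the slope. So $F$ is a sheaf on the surface $\Sigma=\Tot(L)$. By stability and Serre duality on $\Sigma$, the moduli space $M$ is smooth, with obstruction bundle $\Lambda\oplus\Lambda^\vee$, where $\Lambda=\Ext^1_\Sigma(F,F\otimes K)$ is isotropic. By \eqref{porteous}, we have to integrate $\pm c_2(-\dR\pi_*\BF)\,e(\Lambda)$ over $M$.

On a fixed component $M_0$, the normal weights are non-zero multiples of $a$, and $\Lambda$ has weights $w+ja$. Let $\Lambda_0$ be the part of weight $w$. A fixed sheaf is a chain of non-zero bundles $F_1,\ldots,F_m$ on $\p^1$, of ranks $r_i$, with non-zero maps $F_i\to F_{i+1}\otimes L$. Consider the complex
$$E^\bullet=\Big[\bigoplus_i\mathcal{E}nd(F_i)\to\bigoplus_i\hH om(F_i,F_{i+1}\otimes L)\Big].$$
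Then $\dim M_0=1-\chi(E^\bullet)$, and $\Lambda_0=H^1(E^\bullet\otimes K)$ is the only cohomology of $E^\bullet\otimes K$. Hence
$$\operatorname{rk}\Lambda_0-\dim M_0=-1+r_1^2+r_m^2+\sum_{i<m}(r_i-r_{i+1})^2.$$
Unless all $r_i=1$, this is at least three, so $w^2$ divides $e(\Lambda_0)$.

If all $r_i=1$, let $D_i$ be the divisor of zeros of the $i$-th map. Then $E^\bullet\cong\oO\oplus\bigoplus_i[\oO\to\oO(D_i)]$. The first summand, and each summand with $D_i\neq0$, gives a trivial quotient $H^1(K)$ of $\Lambda_0$. (These are analogues of the extra cosections in \cite{MT}.) So $w$ divides $e(\Lambda_0)$, and $w^2$ does unless all $D_i=0$.

In the remaining case $F_{i+1}=F_i\otimes L^{-1}$, and $\chi(F)=-1$ reads
$$k\big(2\chi(F_1)-l(k-1)\big)=-2.$$
So $k=1$, or $k=2$ and $l$ is odd. If $k=1$, or $k=2$ and $l=1$, then $H^0(F)=0$ and $c_2(-\dR\pi_*\BF)=0$. Otherwise the coefficient of $w$ is homogeneous of degree zero in $a$, so it is a rational number.
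\end{proof}

\begin{prop}\label{relations}
The series $A_5$ is constant, and
$$A_6=A_5=-A_4,\qquad A_3=\frac{A_2}{24}-\frac{A_1}{1152},\qquad\frac{5A_1}{96}-\frac{A_2}2=\frac{3A_5}2.$$
\end{prop}
\begin{proof}
Multiply the degree $k$ part of \eqref{formula} by $k^{-x}$ and sum over $k$. For even $l$, Lemmas \ref{local gw} and \ref{local pairs} give $\sum g_iA_i=0$, that is,
$$\kappa^2\Big(\frac{A_1}{1152}-\frac{A_2}{24}+A_3\Big)+r\,(A_4+A_5)+2s^2(A_5-A_6)=0.$$
Here $s$ is arbitrary if $l=0$, and $s=0$ otherwise. The cases $l=0$ and $l=2$ give the first two relations. In particular, $\sum g_iA_i$ vanishes for all $l$.

For odd $l$, we use
$$\sum_k(-1)^{k-1}k^{e-x}=(1-2^{e+1-x})\,\zeta(x-e).$$
At $s=0$ we have $\kappa^2=4l^2a^2$ and $r=2a^2$. With $p_1=0$, we obtain
$$p_l\,2^{-x}=-\frac{2^{-x}}{a^2}\sum_i2^{e_i+1}g_iA_i=-2^{-x}\left[4l^2\Big(\frac{16A_1}{1152}-\frac{4A_2}{24}+A_3\Big)+2\Big(A_4+\frac{A_5}4\Big)\right].$$
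By the first two relations, this says
$$l^2\Big(\frac{5A_1}{96}-\frac{A_2}2\Big)-\frac{3A_5}2=-p_l.$$
The case $l=1$ is the third relation. The case $l=3$ then gives $12A_5=-p_3$, which is a constant.
\end{proof}

\subsection{Multiple fiber classes on $K3\times K3$}
Let $X=S\times S'$ and $\beta\in H_2(S,\BZ)$. Then $\overline M_{g,l}(X,\beta)=\overline M_{g,l}(S,\beta)\times S'$. The virtual class is obtained from the reduced class for $S$ by capping with $e(\mathbb{E}^\vee\boxtimes T_{S'})$, where $\mathbb{E}$ is the Hodge bundle. By Mumford's relation, this factor is $24\pt$ in genus one and $0$ in genus two, where $\pt$ is the point class. By the string, divisor and dilaton equations, $G^1_\beta=G^3_\beta=G^6_\beta=0$ and
\begin{equation}\label{k3}
G^2_\beta=576\,\langle\pt\rangle^S_{1,\beta},\qquad G^4_\beta=24\,\beta^2\,\langle\,\rangle^S_{0,\beta},\qquad G^5_\beta=-48\,\langle\,\rangle^S_{0,\beta}.
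\end{equation}

\begin{prop}\label{fiber}
We have $A_2=2A_5$.
\end{prop}
\begin{proof}
Let $S$ be an elliptic $K3$ surface with a section and integral fibers, and let $\beta$ be $k$ times the fiber class. The Yau-Zaslow formula in all divisibilities \cite{KMPS} gives $\langle\,\rangle^S_{0,\beta}=24\sum_{d|k}d^{-3}$. The one-pointed genus one maps through a general point are the isogenies of degree $k$ onto the fiber through it. The moduli space is smooth of the reduced dimension at these maps, so $\langle\pt\rangle^S_{1,\beta}=\sum_{d|k}d$.

A connected curve in class $\beta$ is supported on a fiber $C$, which has trivial normal bundle in $X$. The structure sheaf of a subscheme supported on $C$ is filtered by quotients of $\oO_C$, so it has $\chi\geqslant0$. By \eqref{stable}, there are no JS pairs with $\chi=-1$. Now \eqref{reduced formula} and \eqref{k3} give
$$0=\zeta(x)\,(576\,A_2-1152\,A_5),$$
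and the claim follows.
\end{proof}

\subsection{Proof of Theorem \ref{main}}\label{sect proof}
Propositions \ref{relations} and \ref{fiber} give $A_1=48A_5$, so all the $A_i$ are constant. Since $a_1(1)=1$, we get
$$(A_1,\ldots,A_6)=\Big(1,\ \frac1{24},\ \frac1{1152},\ -\frac1{48},\ \frac1{48},\ \frac1{48}\Big).$$
Dividing by $\zeta(x-e_i)$ gives $a_i(k)=A_i\,\mu(k)\,k^{e_i}$. So the right hand side of \eqref{reduced formula} is the invariant $n_{2,\beta}$ of Definition \ref{def gv}. This proves the theorem in the JS chamber, and Proposition \ref{wall} extends it to all chambers. Integrality of the pair invariants was noted in \S\ref{sect red}. \qed

\subsection{Proofs of the corollaries}\label{sect appl}
\begin{proof}[Proof of Corollary \ref{cor desc}]
We argue as in \cite[App.~A]{COT2}. By Theorem \ref{main} and \eqref{porteous}, $n_{2,\beta}$ is the integral of $c_2(-\dR\pi_*\BF)$ over $[M_{-1}(X,\beta)]^{\vir}$. The duality $F\mapsto\mathcal{E}xt^3(F,\oO_X)$ identifies $M_{-1}(X,\beta)$ with $M_1(X,\beta)$, compatibly with the obstruction theories. It takes the integrand to $c_2(\dR\pi_*\BF)$, which equals $-\ch_2(\dR\pi_*\BF)$ by the normalization. The Grothendieck-Riemann-Roch formula finishes the proof.
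\end{proof}

\begin{proof}[Proof of Corollary \ref{cor k3}]
Let $\Phi=q^{-1}\prod(1-q^m)^{-24}$, and write
$$\Phi=\sum N_0(h)q^h,\qquad\Phi\cdot q\frac{d}{dq}G_2=\sum N_1(h)q^h.$$
The formulae for primitive classes \cite{BL} and the multiple cover formula for $K3$ surfaces \cite{KMPS,OP} state that
$$\langle\,\rangle^S_{0,\beta}=\sum_{k\alpha=\beta}k^{-3}N_0(\alpha^2/2),\qquad\langle\pt\rangle^S_{1,\beta}=\sum_{k\alpha=\beta}k\,N_1(\alpha^2/2).$$
Substitute these and \eqref{k3} into Definition \ref{def gv}. By M\"obius inversion,
$$n_{2,\beta}=24N_1(h)-(h+1)N_0(h),\qquad h=\beta^2/2.$$
Since $q\frac{d}{dq}\Phi=24\,G_2\Phi$, this is the stated coefficient.
\end{proof}

\end{document}
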